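\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry,amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\renewcommand{\a}{\mathfrak{a}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}

\title{A coarse Ferrand--Obata theorem in arbitrary signature}
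\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed pseudo-Riemannian manifold of signature $(p,q)$, with $p\leq q$. We prove that if its conformal group coarsely contains the product of $p$ trivalent trees and a line, then $M$ is covered by the universal Einstein universe. No isometry group in this signature is that large, and neither a tree nor the line can be removed. The metric is only assumed smooth, and no algebraic hypothesis is made on the transformations. This extends to arbitrary groups the rigidity known for simple Lie groups and their uniform lattices in maximal rank. It also constrains lattices one rank below the maximum.
\end{abstract}

\tableofcontents

\section{Introduction}

The program of Zimmer, and of D'Ambra and Gromov \cite{DG}, asks which compact geometric structures have a large automorphism group. Riemannian conformal geometry has a complete answer: by the theorem of Ferrand and Obata \cite{Fe,Ob}, only the round sphere has a non-compact conformal group. In indefinite signature, known characterizations of the model space by the size of its group assume that a Lie group, or a lattice in one, is acting. This article gives a characterization that depends only on the large-scale geometry of the conformal group.

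Throughout, $(M,g)$ is a closed, connected, smooth pseudo-Riemannian manifold of signature $(p,q)$, with $1\leq p\leq q$ and $p+q\geq 3$. We write $T$ for the trivalent tree.

\subsection{Isometry groups from the coarse point of view}

Gromov observed that the isometry group of $(M,g)$ embeds coarsely in $O(p,q)$ \cite[\S 4.1]{Gr}. Frances used this to prove a Tits alternative for Lorentzian isometry groups \cite{Fr4}.

The rank of $O(p,q)$ is visible at large scale. A symmetric space of non-compact type and rank $p$ contains a quasi-isometric copy of $T^p$ (Bensaid and Nguyen \cite{BN}), but no coarse copy of $T^p\times\Z$ (Bensaid \cite{Be}). Thus a group that coarsely contains $T^p\times\Z$ is too large to be an isometry group in signature $(p,q)$. For $p=0$, the condition says that the group has a non-compact, compactly generated closed subgroup.

\subsection{Conformal dynamics: earlier results}

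The model of conformal geometry is the Einstein universe $\Ein^{p,q}$, the projectivized null cone of $\R^{p+1,q+1}$. Its universal cover is denoted $\widetilde{\Ein}{}^{p,q}$.

A first attempt to extend the Ferrand--Obata theorem replaces non-compactness by \emph{essentiality}, which means that no metric in the conformal class is invariant. This fails. There are many essential conformally flat Lorentzian manifolds \cite{Fr1}, and there are essential manifolds that are not conformally flat as soon as $p\geq2$ \cite{Fr3}.

Positive results hold under algebraic hypotheses.
\begin{itemize}
\item A simple Lie group acting conformally and non-trivially has real rank at most $p+1$ \cite{Zi}. In the equality case, $M$ is a quotient of $\widetilde{\Ein}{}^{p,q}$ \cite{BaN,FZ}. See \cite{BFM} for other connected groups and other Cartan geometries.
\item Pecastaing \cite{Pe1} proved the same bound for unbounded actions of uniform lattices in higher-rank simple Lie groups, with conformal flatness in the equality case. He then identified the manifold when $p\geq2$ \cite{Pe2}. His proof relies on cocycle super-rigidity and on invariant measures constructed as in \cite{BFH}.
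\end{itemize}

\subsection{Main result}

We use the regular maps of Benjamini, Schramm and Tim\'ar \cite{BST}, which include all coarse embeddings.

\begin{definition}
A map $\varphi$ from the vertices of a graph of bounded degree to a locally compact group $H$ is \emph{regular} if:
\begin{enumerate}
\item[(i)] the elements $\varphi(y)\varphi(y')^{-1}$, for adjacent vertices $y,y'$, lie in a compact subset of $H$;
\item[(ii)] for every compact $C\subset H$, the cardinality of $\varphi^{-1}(Ch)$ is bounded independently of $h\in H$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a closed, connected, smooth pseudo-Riemannian manifold of signature $(p,q)$, with $1\leq p\leq q$ and $p+q\geq3$.
\begin{enumerate}
\item There is no regular map $T^{p+1}\times\Z\to\Conf(M,g)$.
\item If there is a regular map $T^{p}\times\Z\to\Conf(M,g)$, then $(M,g)$ is conformally flat, and its universal cover is conformally diffeomorphic to $\widetilde{\Ein}{}^{p,q}$.
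\end{enumerate}
\end{theorem}

The substance of the theorem is (2). For coarse embeddings, (1) also follows from Gromov's observation and Bensaid's theorem. The following examples show that both statements are sharp.

\begin{example}
The conformal group of $\Ein^{p,q}$ has real rank $p+1$, so it coarsely contains $T^{p+1}$.
\end{example}

\begin{example}
The Hopf manifold $(\R^{p,q}\setminus\{0\})/\langle2\,\mathrm{id}\rangle$ is not covered by $\widetilde{\Ein}{}^{p,q}$. Its conformal group contains $O(p,q)$, hence a coarse copy of $T^p$. So the line cannot be dropped in (2).

When $q>p$, the subgroup $O(p-1,p)\times O(1,q-p)$ coarsely contains $T^{p-1}\times\Z^{q-p-1}$. So, for large $q$, a tree cannot be traded for any given number of lines.
\end{example}

\begin{example}
Take the product of $p$ closed anti-de Sitter manifolds $\SL(2,\R)/\Lambda$ and a Riemannian surface of non-constant curvature. It has index $p$, and its isometry group coarsely contains $T^p$. It is not conformally flat.
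\end{example}

\subsection{Consequences for discrete groups}

We call a conformal action of a discrete group \emph{faithful at large scale} if it has finite kernel and discrete image in $\Conf(M,g)$. We call $M$ \emph{standard} if it is covered by $\widetilde{\Ein}{}^{p,q}$.

\begin{corollary}\label{cor:products}
Let $\Gamma_1,\dots,\Gamma_p,\Lambda$ be infinite finitely generated groups. Assume that each $\Gamma_i$ is non-amenable or contains a free sub-semigroup on two generators. If $\Gamma_1\times\dots\times\Gamma_p\times\Lambda$ has a conformal action on $M$ that is faithful at large scale, then $M$ is standard.
\end{corollary}

For instance, a closed Lorentzian manifold whose conformal group contains a discrete copy of $F_2\times\Z$ is a quotient of $\R\times\mathbf S^{q}$ with its usual conformal structure.

\begin{corollary}\label{cor:lattices}
Let $\Gamma$ be a uniform lattice in a finite product of isotropic almost simple algebraic groups over local fields, and let $r$ be the sum of their ranks. Assume that $\Gamma$ has a conformal action on $M$ that is faithful at large scale. Then $r\leq p+1$, and:
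\begin{enumerate}
\item if $r=p+1$, then $M$ is standard;
\item if $r=p$ and $M$ is not standard, then every compactly generated closed subgroup of the centralizer of $\Gamma$ in $\Conf(M,g)$ is compact.
\end{enumerate}
\end{corollary}

For lattices in higher-rank simple Lie groups, unbounded actions are faithful at large scale \cite[\S4.1]{Pe1}. So the rank bound and (1) recover Theorem 1 of \cite{Pe1} and the conformal theorem of \cite{Pe2}, without the restriction $p\geq 2$.

\begin{remark}
Theorem \ref{thm:main} does not classify the manifolds whose conformal group lies below the threshold. In particular, it does not settle the Lorentzian Lichnerowicz conjecture, which concerns all essential groups.
\end{remark}

\subsection{Organization of the article and ideas of proofs}

Section \ref{s:cartan} sets up the Cartan bundle and defines \emph{homothetic sequences}. These are sequences of conformal maps that contract all directions at almost the same exponential rate. Part (2) of the theorem is obtained by constructing such a sequence and then showing that its existence determines $M$.

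A regular map provides no group action to suspend. In Section \ref{s:suspension} we use instead the closure of its translates, as in Gromov's construction of topological couplings. A solvable group acting transitively on $T^r\times\Z$ preserves a probability measure on this space. A counting argument shows that the holonomy along the trees is small only with exponentially small probability. This estimate replaces the super-rigidity and entropy arguments of \cite{Pe1}. It is close in spirit to the volume arguments of \cite{Be}.

In Section \ref{s:lyapunov} we deduce that the Lyapunov vectors of the $p$ trees span a hyperplane in a Cartan subspace of $\mathfrak{so}(p+1,q+1)$. The line may have zero exponents, because it may be embedded along a horocycle. In Section \ref{s:homothety} we nevertheless extract the missing direction from it. We stop it at a large finite time, move the base point, and correct the result with the trees. The displacement of the base point is a computation in $\SL(2,\R)$, of the kind used in \cite{FM}.

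Section \ref{s:global} shows that one homothetic sequence forces $M$ to be standard. Proving local flatness from contractions is classical, see \cite{Fr2}. Embedded Minkowski patches and their relative compactness were used in \cite{Pe2}, on a manifold already known to be flat and covered by such patches. Here we start from a single patch, and obtain its neighbours by alternating between the sequence and its inverse. The corollaries are proved in Section \ref{s:corollaries}.

\subsection{Conventions and notations}\label{ss:conv}

We write $Q$ for the quadratic form of $\R^{p,q}$. Fix a basis made of hyperbolic pairs $e_i,e_i^*$ $(1\leq i\leq p)$ and an orthonormal basis of their positive definite orthogonal complement. Let $V=\R e_0\oplus\R^{p,q}\oplus\R e_0^*$, where $e_0,e_0^*$ is one more hyperbolic pair, and let $G=O(V)$.

Give $V$ the Euclidean norm for which this basis is orthonormal. Then $\|h^{-1}\|=\|h\|$ for $h\in G$, and the elements of $G$ preserving the norm form a maximal compact subgroup $K$.

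Let $\X\simeq\mathbf S^p\times\mathbf S^q$ be the space of null rays of $V$. It is a double cover of $\Ein^{p,q}$. Let $o$ be the ray of $e_0$ and $P$ its stabilizer, so that $\X=G/P$.

We have the usual grading $\g=\g_{-1}\oplus\g_0\oplus\g_1$, with $\p=\g_0\oplus\g_1$ and $\g_{\pm1}\simeq\R^{p,q}$. For $v\in\g_{-1}$ we write $n(v)=\exp v$, so that
\[
n(v)e_0=e_0+v-\tfrac12Q(v)e_0^*.
\]
For $t\in\R$ and $R\in O(p,q)$, let $d(t,R)=\mathrm{diag}(e^t,R,e^{-t})$. It acts on $\g_{-1}$ by $e^{-t}R$ and on $\g_1$ by $e^tR$. Every element of $P$ can be written uniquely as $d(t,R)\exp\xi$ with $\xi\in\g_1$.

The Cartan subspace $\a$ has coordinates $(t,\lambda_1,\dots,\lambda_p)$, which are the weights of $e_0,e_1,\dots,e_p$. We put $\lambda=(\lambda_1,\dots,\lambda_p)$ and $E=(1,0,\dots,0)$, so that $\exp(tE)=d(t,1)$.

A subset of a manifold is \emph{bounded} if it is relatively compact. Curves are piecewise $C^1$.

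\section{The Cartan bundle and homothetic sequences}\label{s:cartan}

The conformal class of $g$ determines a principal $P$-bundle $\pi:B\to M$ and a Cartan connection $\omega\in\Omega^1(B,\g)$. The group $\Conf(M,g)$ acts freely and properly on $B$, by bundle automorphisms preserving $\omega$ (see \cite{Ko,Sh}). Points of $B$ are called frames.

The curvature is a $\Conf(M,g)$-invariant map $\kappa:B\to\Lambda^2(\g/\p)^*\otimes\g$ satisfying
\begin{equation}\label{eq:curv}
\kappa(bh)(u,v)=\Ad(h^{-1})\,\kappa(b)(\Ad(h)u,\Ad(h)v),\qquad h\in P.
\end{equation}
It vanishes over an open set exactly when $(B,\omega)$ is locally isomorphic there to $G$ with its Maurer--Cartan form $\omega_G$. A Euclidean norm on $\g$ gives Riemannian metrics on $B$ and $G$, through $\omega$ and $\omega_G$.

\subsection{Following curves}

A curve $\beta$ in $B$ \emph{follows} a curve $\gamma$ in $G$ if $\omega(\dot\beta)=\omega_G(\dot\gamma)$. This is an ordinary differential equation for $\beta$, and it is unchanged by left translation of $\gamma$. We write $\exp(b,Y)$ for the endpoint of the curve that starts at $b$ and follows $\tau\mapsto\exp(\tau Y)$, $\tau\in[0,1]$.

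We use two standard facts.
\begin{itemize}
\item Sufficiently short curves can be followed from all frames of a given compact set, and the resulting curves stay in a compact set.
\item Suppose that curves $\gamma_k$ of bounded length are followed from $b$ inside a fixed compact set, and that $b_k\to b$. By Gronwall's lemma, $\gamma_k$ can be followed from $b_k$ for large $k$, and the distance between the two solutions tends to $0$.
\end{itemize}

\begin{lemma}\label{lem:slide}
Let $f\in\Conf(M,g)$ satisfy $f(b)=b'h$, with $h\in P$. Let $\gamma,\gamma'$ be curves in $G$ starting at $1$, and let $\rho$ be a curve in $P$ with $h\gamma=\gamma'\rho$. Then $\gamma$ can be followed from $b$ if and only if $\gamma'$ can be followed from $b'$. In that case the two solutions satisfy $f\circ\beta=\beta'\rho$.
\end{lemma}

\begin{proof}
By the axioms of a Cartan connection, $\beta'$ follows $\gamma'$ if and only if $\beta'\rho$ follows $\gamma'\rho=h\gamma$. Moreover $f$ preserves $\omega$, and $\rho(0)=h$.
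\end{proof}

\subsection{Homothetic sequences}

\begin{definition}
A sequence $(f_k)$ in $\Conf(M,g)$ is \emph{homothetic}, with \emph{source} $b$ and \emph{target} $b'$, if there are frames $b_k\to b$ and $b_k'\to b'$ such that
\[
f_k(b_k)=b_k'd_k,\qquad d_k=d(t_k,R_k),\qquad t_k\to+\infty,\qquad \log\|R_k\|=o(t_k).
\]
\end{definition}

\begin{lemma}\label{lem:absorb}
Suppose that $f_k(b_k)=b_k'\,l_k\exp(t_kE)$, where $(b_k)$ and $(b_k')$ are bounded, $t_k\to+\infty$, and $l_k\in P$ satisfies $\log\|l_k\|=o(t_k)$. Then $(f_k)$ has a homothetic subsequence.
\end{lemma}

\begin{proof}
Write $l_k=d(s_k,R_k)\exp\xi_k$. The quantities $s_k$, $\log\|R_k\|$ and $\log(1+|\xi_k|)$ are $o(t_k)$, and
\[
l_k\exp(t_kE)=d(s_k+t_k,R_k)\exp(e^{-t_k}\xi_k).
\]
The last factor tends to $1$, so it can be absorbed in $b_k$.
\end{proof}

\section{The suspension of a regular map}\label{s:suspension}

Until the end of Section \ref{s:homothety}, we fix $r\in\{p,p+1\}$ and a regular map $\varphi:T^r\times\Z\to\Conf(M,g)$.

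\subsection{Suspension space}

Identify the vertices of $T$ with the balls of $\Q_2$. The group $\Z\ltimes\Q_2$ of maps $x\mapsto2^ax+u$ acts transitively on them, and the stabilizer of the ball $\Z_2$ is the group of translations by $\Z_2$. Hence the solvable locally compact group
\[
S=(\Z\ltimes\Q_2)^r\times\Z
\]
acts transitively on the vertices of $T^r\times\Z$. Let $y_0=(\Z_2,\dots,\Z_2,0)$. Let $A=\Z^r<S$ be the group of dilations, with the norm $|a|=\max|a_i|$, and let $z$ generate the last factor of $S$.

Let $\Phi$ be the closure, for pointwise convergence, of the set of maps
\[
y\mapsto\varphi(sy)\varphi(sy_0)^{-1},\qquad s\in S.
\]
By (i), $\Phi$ is compact and metrizable. Its elements satisfy (ii) with uniform bounds.

Put $\Omega=\Phi\times M$. For $\x=(\psi,x)\in\Omega$ and $s\in S$, define
\[
f(s,\x)=\psi(s^{-1}y_0),\qquad s\x=\big(\psi(s^{-1}\,\cdot\,)f(s,\x)^{-1},\ f(s,\x)x\big).
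\]
This is a continuous action of $S$ on $\Omega$, and $f:S\times\Omega\to\Conf(M,g)$ is a continuous cocycle. Since $S$ is amenable, it has an ergodic invariant probability measure $\mu$ on $\Omega$.

Choose a Borel section $\sigma:M\to B$ with bounded image, and write $\sigma(\x)=\sigma(x)$. The \emph{holonomy cocycle} $h:S\times\Omega\to P$ is defined by
\[
f(s,\x)\,\sigma(\x)=\sigma(s\x)\,h(s,\x).
\]
It is bounded when $s$ stays in a compact set. For fixed $\x$, it depends only on the vertex $s^{-1}y_0$, and it equals $1$ when $s$ fixes $y_0$.

\subsection{Counting}

\begin{lemma}\label{lem:count}
There is $c_0>0$ such that, for all $\x\in\Omega$ and $R\geq2$, at most $R^{c_0}$ vertices $s^{-1}y_0$ satisfy $\|h(s,\x)\|\leq R$.
\end{lemma}

\begin{proof}
The right Haar measure of $P_R=\{h\in P:\|h\|\leq R\}$ grows polynomially in $R$. So, given a compact neighbourhood $D$ of $1$ in $P$, we can cover $P_R$ by polynomially many sets $Dh_i$.

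Let $C\subset B$ be a compact set containing $\sigma(M)$. Suppose that $\psi(y)\sigma(x)$ and $\psi(y')\sigma(x)$ both lie in $CDh_i$. Then $\psi(y')\psi(y)^{-1}$ sends a point of $CD$ into $CD$. By properness, it lies in a fixed compact subset of $\Conf(M,g)$. By (ii), each index $i$ therefore accounts for a bounded number of vertices.
\end{proof}

\begin{proposition}\label{prop:small}
For all $a\in A$, $m\in\Z$ and $R\geq2$,
\[
\mu\{\x:\|h(az^m,\x)\|\leq R\}\leq R^{2c_0}\,2^{-|a|}.
\]
\end{proposition}

\begin{proof}
Put $s=az^m$, and let $F$ be the set to be estimated. Replacing $s$ by $s^{-1}$ does not change $\mu(F)$, so we may assume that $a_i=|a|$ for some $i$.

Let $U_0=\Z_2$ in the $i$-th factor of $S$, and let $U=s^{-1}U_0s=2^{-|a|}\Z_2$. The orbit $Uy_0$ has $2^{|a|}$ elements. Let $\nu$ be the Haar probability measure of $U$, and let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto the $U$-invariant functions. Then
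\[
\int_F\nu\{u:u\x\in F\}\,d\mu(\x)=\|\Pi\mathbf 1_F\|^2\geq\mu(F)^2.
\]
So, if $\mu(F)>0$, there is $\x\in F$ with $\nu\{u:u\x\in F\}\geq\mu(F)$.

For $u\in U$ we have $su=u_0s$ with $u_0\in U_0$, and $u_0$ fixes $y_0$. The cocycle identity gives
\[
h(s,u\x)\,h(u,\x)=h(s,\x).
\]
Hence $\|h(u,\x)\|\leq R^2$ whenever $u\x\in F$. These elements $u$ give at least $\mu(F)2^{|a|}$ vertices $u^{-1}y_0$, and Lemma \ref{lem:count} concludes.
\end{proof}

The uniformity in $m$ will be important. Along the line we know much less. Lemma \ref{lem:count} only gives
\begin{equation}\label{eq:line}
\sum_{m\in\Z}\mu\{\x:\|h(z^m,\x)\|\leq R\}\leq R^{c_0}.
\end{equation}

\section{Lyapunov functionals}\label{s:lyapunov}

\subsection{Adapted frames}

We apply the higher-rank Oseledec theorem \cite[Theorem 2.4]{BRH} to the restriction of $h$ to $A$, on each ergodic component. For almost every $\x$, it gives a finite set of linear forms $\alpha$ on $\R^r$ and a measurable $A$-equivariant splitting $V=\bigoplus V_\alpha(\x)$ such that
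\[
\log|h(a,\x)v|=\alpha(a)+o(|a|)\qquad (v\in V_\alpha(\x)\setminus\{0\},\ |a|\to\infty).
\]
The space $V_\alpha(\x)$ is exactly the set of $v$ with $\log|h(a,\x)v|\leq\alpha(a)+o(|a|)$. We record four consequences.

\begin{enumerate}
\item Since $z$ commutes with $A$ and $h(z,\cdot)$ is bounded, the splitting is also equivariant under $z$.
\item The function $|h(a,\x)e_0|$ is a multiplicative cocycle. It has a Lyapunov functional $\alpha_0$, and $e_0\in V_{\alpha_0}(\x)$.
\item Since $h$ preserves the bilinear form, $V_\alpha\perp V_{\alpha'}$ unless $\alpha+\alpha'=0$ (compare \cite[\S3]{Pe1}). So for $\alpha\neq0$, the spaces $V_\alpha$ and $V_{-\alpha}$ are isotropic and in duality, and $V_0$ is non-degenerate.
\item The functionals, their multiplicities, and $\alpha_0$ are almost everywhere constant.
\end{enumerate}

To see (4), note that these data are invariant under $A$ and $z$. For $u\in\Q_2^r$, we have
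\[
h(a,u\x)h(u,\x)=h(aua^{-1},a\x)h(a,\x),
\]
and $aua^{-1}$ stays bounded when $a$ ranges over the positive orthant. So the growth rates at $\x$ and at $u\x$ agree on an open cone, which determines the functionals. Now use the ergodicity of $S$.

By (2) and (3), we can choose measurably a basis of $V$ with the same Gram matrix as the basis of Section \ref{ss:conv}, beginning with $e_0$, and made of vectors of the spaces $V_\alpha(\x)$. By (4), the functional attached to each basis vector can be taken independent of $\x$.

We thus obtain a linear map $\chi:\R^r\to\a$ and a measurable map $\gamma_0:\Omega\to P$ such that $\gamma_0(\x)$ sends the weight spaces of $\chi(\R^r)$ onto the corresponding spaces $V_\alpha(\x)$. Put $b(\x)=\sigma(\x)\gamma_0(\x)$, and let $Z$ be the centralizer of $\chi(\R^r)$ in $P$. Then, almost everywhere,
\begin{align}
f(a,\x)\,b(\x)&=\sigma(a\x)\,l(a,\x)\exp\chi(a),& \log\|l(a,\x)\|&=o(|a|),\label{eq:A}\\
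f(z^m,\x)\,b(\x)&=b(z^m\x)\,\zeta(m,\x),& \zeta(m,\x)&\in Z.\label{eq:z}
\end{align}
Indeed, $l(a,\x)=h(a,\x)\gamma_0(\x)\exp(-\chi(a))$ belongs to $P$ and sends each basis vector to a vector of norm $e^{o(|a|)}$. Equation \eqref{eq:z} restates (1).

\begin{lemma}\label{lem:inj}
The map $\chi$ is injective.
\end{lemma}

\begin{proof}
Otherwise there are $a_k\in A$ with $|a_k|\to\infty$ and $\chi(a_k)$ bounded. By \eqref{eq:A}, $\log\|h(a_k,\x)\|=o(|a_k|)$ almost everywhere. This contradicts Proposition \ref{prop:small}.
\end{proof}

\subsection{The centralizer of the Lyapunov directions}\label{ss:centralizer}

Suppose that $r=p$ and that $\lambda\circ\chi$ is not injective. By Lemma \ref{lem:inj}, $E\in\chi(\R^p)$. Choose $a_k\in A$ with $\chi(a_k)=kE+O(1)$. Then \eqref{eq:A} and Lemma \ref{lem:absorb} give a homothetic sequence.

We exclude this case from now on. Then $\chi(\R^r)=\ker\delta$ for a linear form $\delta$ on $\a$, where
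\begin{itemize}
\item $\delta=0$ if $r=p+1$;
\item $\delta=t-\ell(\lambda)$ for some linear form $\ell$, if $r=p$.
\end{itemize}
In both cases $\lambda_1,\dots,\lambda_p$ are independent on $\ker\delta$.

\begin{lemma}\label{lem:Z}
We have $Z=K_0\exp(\a)\exp(\n)$, where $K_0<K\cap P$ centralizes $\a$. Here $\n\subset\g_1$ is the root space of $\delta$ if $\delta$ is a root, and $\n=0$ otherwise. The projection $Z\to\a$ is a homomorphism.
\end{lemma}

\begin{proof}
An element of $P$ lies in $Z$ if and only if it preserves the weight spaces of $\ker\delta$ in $V$. There are three cases.

If $r=p+1$, or if $\ell\notin\{0,\pm\lambda_i\}$, these are the weight spaces of $\a$. Then $Z=K_0\exp\a$, where $K_0$ is the product of $O(q-p)$ and a finite group.

If $\ell=\pm\lambda_i$, the only change is that $e_0$ lies in a two-dimensional weight space, together with $e_i$ or $e_i^*$. An element of $Z$ acts on this plane by a triangular matrix. This adds the root group of $t\mp\lambda_i$.

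If $\ell=0$, the only change is that $e_0$ and $e_0^*$ join the zero weight space, which becomes $\R^{1,q-p+1}$. The stabilizer of $o$ in its orthogonal group is $(\R_{>0}\times O(q-p))\ltimes\R^{q-p}$. This adds the root group of $t$.
\end{proof}

Suppose that $\n\neq0$, and let $H_\delta\in\a$ be the coroot of $\delta$, so that $\delta(H_\delta)=2$. Every element of $\n$ can be written $c\xi$, where $c\geq0$ and $(\xi,H_\delta,v)$ is an $\mathfrak{sl}_2$-triple with $v\in\g_{-1}$ in the root space of $-\delta$. The pairs $(\xi,v)$ can be taken in a fixed compact set. If $\n=0$, we take $c,\xi,H_\delta,v$ all equal to $0$.

Multiplying $2\times2$ matrices gives, for $H\in\a$ and $\tau\geq0$,
\begin{equation}\label{eq:sl2}
\exp(H)\exp(c\xi)\,n(\tau v)=n\Big(\frac{e^{-\delta(H)}\tau}{1+c\tau}\,v\Big)\exp\big(H+\log(1+c\tau)H_\delta\big)\exp\Big(\frac{c}{1+c\tau}\,\xi\Big).
\end{equation}

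\section{Bound on the rank and construction of a homothetic sequence}\label{s:homothety}

\subsection{Choosing a scale on the line}

By Egorov's theorem, there is a set $\Omega_1$ with $\mu(\Omega_1)\geq9/10$ on which $\gamma_0$ is bounded and the estimate in \eqref{eq:A} is uniform. Fix $\tau_0>0$ so small that the frames $\exp(b(\x),\tau v)$ are defined and bounded, for $\x\in\Omega_1$, $0\leq\tau\leq\tau_0$, and $v$ in the compact set above.

Let $j\geq2$. By \eqref{eq:line}, there is $m_j$ such that $\|h(z^{m_j},\x)\|>j$ outside a set of measure $1/10$. So the set of $\x$ satisfying
\[
\x\in\Omega_1,\qquad z^{m_j}\x\in\Omega_1,\qquad \|h(z^{m_j},\x)\|>j
\]
has measure at least $7/10$. For such $\x$, write
\[
\zeta(m_j,\x)=u\exp(H)\exp(c\xi),\qquad u\in K_0.
\]
Replacing $(m_j,\x)$ by $(-m_j,z^{m_j}\x)$ preserves the three conditions and changes $H$ into $-H$. We may therefore assume that $\delta(H)\geq0$ on a subset of measure at least $1/3$.

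Partition this subset according to the unit cube of $\a\times\R\simeq\R^{p+2}$ that contains $(H,\log(1+c))$. The series $\sum_{k\in\Z^{p+2}}(1+|k|)^{-p-3}$ converges. So there is a piece $F_j$ with the following property. Pick $\x_j\in F_j$, with data $u_j,H_j,c_j,\xi_j,v_j$, and put
\[
N_j=|H_j|+\log(1+c_j).
\]
Then
\begin{equation}\label{eq:mass}
\mu(F_j)\geq C^{-1}(1+N_j)^{-p-3},
\end{equation}
with $C$ independent of $j$. Moreover $N_j\to\infty$, because $\|h(z^{m_j},\x_j)\|>j$ and $\gamma_0$ is bounded on $\Omega_1$.

For $\x\in F_j$ and $a\in A$, equations \eqref{eq:A} and \eqref{eq:z} give
\begin{equation}\label{eq:total}
f(az^{m_j},\x)\,b(\x)=\sigma(az^{m_j}\x)\;l(a,z^{m_j}\x)\,u\;\exp(H+\chi(a))\exp(c\xi).
\end{equation}

The part of this holonomy that the trees cannot cancel is measured by
\[
D_j=\delta(H_j)+2\log(1+\tau_0c_j).
\]
Both terms are non-negative.

\begin{lemma}\label{lem:D}
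We have $\liminf D_j/N_j>0$.
\end{lemma}

\begin{proof}
Suppose that $D_j=o(N_j)$ along a subsequence. Then $\log(1+c_j)=o(N_j)$, $|H_j|\sim N_j$, and $H_j$ lies at distance $o(N_j)$ from $\ker\delta=\chi(\R^r)$. Choose $a_j\in A$ with $H_j+\chi(a_j)=o(N_j)$. Then $|a_j|$ is comparable to $N_j$.

On $F_j$, the quantities $H$ and $\log(1+c)$ differ from $H_j$ and $\log(1+c_j)$ by bounded amounts. So \eqref{eq:total} gives $\log\|h(a_jz^{m_j},\x)\|=o(N_j)$, uniformly for $\x\in F_j$. Proposition \ref{prop:small} then shows that $\mu(F_j)$ is exponentially small in $N_j$. This contradicts \eqref{eq:mass}.
\end{proof}

If $r=p+1$, then $\delta=0$ and $\n=0$, so $D_j=0$. This contradicts Lemma \ref{lem:D}, and \textbf{part (1) of Theorem \ref{thm:main} is proved}.

\subsection{Moving the base point}

\begin{proposition}\label{prop:exists}
If $r=p$, then $\Conf(M,g)$ contains a homothetic sequence.
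\end{proposition}

\begin{proof}
The case where $\lambda\circ\chi$ is not injective was treated in Section \ref{ss:centralizer}. Otherwise, put
\[
H_j'=H_j+\log(1+\tau_0c_j)H_\delta,
\]
so that $\delta(H_j')=D_j$ and $|H_j'|=O(N_j)$.

Choose $a_j\in A$ such that $\lambda(H_j'+\chi(a_j))$ is bounded. Then $|a_j|=O(N_j)$. Since $\delta\circ\chi=0$ and $\delta(E)=1$, we have
\begin{equation}\label{eq:DE}
H_j'+\chi(a_j)=D_jE+O(1).
\end{equation}
Let $f_j=f(a_jz^{m_j},\x_j)$. By \eqref{eq:total},
\[
f_j(b(\x_j))=b_j'\,l_j\exp(H_j+\chi(a_j))\exp(c_j\xi_j).
\]
Here $(b_j')$ is bounded and $\log\|l_j\|=o(N_j)$. By Lemma \ref{lem:D}, $\log\|l_j\|=o(D_j)$ and $D_j\to\infty$.

Apply Lemma \ref{lem:slide} to the curve $\gamma(\tau)=n(\tau v_j)$, $0\leq\tau\leq\tau_0$. By \eqref{eq:sl2}, we can take
\[
\gamma'(\tau)=\exp\big(\phi_j(\tau)\Ad(l_j)v_j\big),\qquad \phi_j(\tau)=\frac{e^{-\delta(H_j)}\tau}{1+c_j\tau}.
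\]
The function $\phi_j$ is increasing, and $\phi_j(\tau_0)\leq\tau_0e^{-D_j/2}$ because $\delta(H_j)\geq0$. So the length of $\gamma'$ tends to $0$. At time $\tau_0$, the lemma gives a bounded sequence of frames $b_j''$ such that
\[
f_j\big(\exp(b(\x_j),\tau_0v_j)\big)=b_j''\,l_j\exp(H_j'+\chi(a_j))\exp\Big(\frac{c_j}{1+c_j\tau_0}\,\xi_j\Big).
\]
The last factor is bounded, since $c_j/(1+c_j\tau_0)\leq1/\tau_0$. Absorb it in the frame on the left. By \eqref{eq:DE}, Lemma \ref{lem:absorb} applies with $t_j=D_j$.
\end{proof}

\section{Conformal flatness and completeness}\label{s:global}

Together with Proposition \ref{prop:exists}, the following statement proves part (2) of Theorem \ref{thm:main}.

\begin{proposition}\label{prop:global}
If $\Conf(M,g)$ contains a homothetic sequence, then $M$ is conformally flat and is covered by $\widetilde{\Ein}{}^{p,q}$.
\end{proposition}

For an open set $W\subset\X$, let $\widehat W$ be its preimage in $G$. A \emph{chart over $W$} is a smooth $P$-equivariant map $J:\widehat W\to B$ with $J^*\omega=\omega_G$. A chart is a local isometry, $\kappa$ vanishes on its image, and $J\circ\gamma$ follows $\gamma$ for every curve $\gamma$ in $\widehat W$. Two charts over a connected open set that agree at one point are equal.

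Let
\[
O=\{x\in\X:\langle x,e_0^*\rangle>0\}=n(\g_{-1})\,o.
\]
This is a copy of $\R^{p,q}$, and $\X$ is the disjoint union of $O$, $-O$ and their common boundary $\partial O$. The boundary consists of the two \emph{vertices}, which are the rays of $\pm e_0^*$, and of a smooth hypersurface $\partial_sO$.

Let $w_\pm\in K$ send $(e_0,e_0^*)$ to $\pm(e_0^*,e_0)$ and fix $\R^{p,q}$ pointwise. In the coordinates $u\mapsto w_\pm n(u)o$ around the vertex $w_\pm o$, the set $O$ is $\{\mp Q(u)>0\}$. We call the connected components of this cone the \emph{sides} of $O$ at the vertex. There are two sides if $p=1$ and the cone is $\{Q<0\}$, and one side otherwise. At a point of $\partial_sO$, the set $O$ has a single side.

\subsection{The Minkowski patch of a source}

\begin{lemma}\label{lem:patch}
If $b$ is the source of a homothetic sequence, there is a chart $J_b$ over $O$ with $J_b(1)=b$. This chart is injective.
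\end{lemma}

\begin{proof}
\emph{Existence.} Let $\gamma$ be a curve in $\widehat O$ starting at $1$. Join $b_k$ to $b$ by a curve whose length tends to $0$. That curve follows a curve in $G$ from $1$ to some $\varepsilon_k$. Let $\gamma_k$ be the latter curve, continued by $\varepsilon_k\gamma$.

For large $k$, the curves $\gamma_k$ have bounded length and lie in a fixed compact subset of $\widehat O$. Write $\gamma_k=n(v_k)\rho_k$, where $v_k$ is a curve in $\g_{-1}$ and $\rho_k$ is a curve in $P$. Then
\[
d_k\gamma_k=n(e^{-t_k}R_kv_k)\cdot d_k\rho_k.
\]
The length of the first factor tends to $0$, so it is followed from $b_k'$ by a curve $\beta_k'$ in a fixed compact set. By Lemma \ref{lem:slide}, $\gamma_k$ can be followed from $b_k$. Hence $\gamma$ can be followed from $b$.

Let $c$ be the endpoint. It does not depend on $k$, and $f_k(c)=\beta_k'(1)d_k\rho_k(1)$. By \eqref{eq:curv},
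\[
|\kappa(c)|\leq C\,\|\Ad d_k^{-1}\|\,\|e^{-t_k}R_k\|^2\leq e^{-t_k+o(t_k)}.
\]
So $\kappa(c)=0$.

The endpoints $c$ obtained in this way form an open set, so all these curves lie over a conformally flat open subset of $M$. Since $O$ is simply connected, the monodromy theorem gives the chart $J=J_b$.

\emph{Injectivity.} Suppose that $J(y)=J(y')$. For large $k$, write $b_k=J(\eta_k)$ with $\eta_k\to1$. Write $y\in\eta_kn(u_k)P$ and $y'\in\eta_kn(u_k')P$, with $u_k,u_k'$ bounded in $\g_{-1}$.

For large $k$, the curve
\[
\tau\mapsto J\big(\eta_kn(u_k+\tau(u_k'-u_k))\big),\qquad 0\leq\tau\leq1,
\]
is defined and projects to a loop in $M$. Apply $f_k$ and multiply on the right by $d_k^{-1}$. We get the curve
\[
\tau\mapsto\exp\big(c_k,\tau e^{-t_k}R_k(u_k'-u_k)\big),\qquad c_k=\exp(b_k',e^{-t_k}R_ku_k),
\]
which still projects to a loop. The frames $c_k$ are bounded, so the maps $u\mapsto\pi(\exp(c_k,u))$ are injective on a fixed neighbourhood of $0$ in $\g_{-1}$. Hence $u_k=u_k'$ for large $k$. Thus $y$ and $y'$ lie in the same fibre, and $y=y'$ by equivariance.
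\end{proof}

We call \emph{patch} any left translate of such a chart, that is, a chart $y\mapsto J_b(y_1^{-1}y)$ over $y_1O$, where $b$ is a source and $y_1\in G$.

\begin{lemma}\label{lem:bounded}
If $J$ is an injective chart over $O$, then $J(K\cap\widehat O)$ is bounded in $B$.
\end{lemma}

\begin{proof}
Fix a compact set $C\subset B$ with $\pi(C)=M$. It suffices to show that every sequence $(y_i)$ in $\widehat O$ with $J(y_i)\in C$ has a subsequence that is bounded in $G$. Indeed, each element of $K\cap\widehat O$ is then the product of a bounded element of $J^{-1}(C)$ and a bounded element of $P$.

Write the unit vector in the direction of $y_i^{-1}e_0^*$ as $\beta_ie_0+\eta_i+\alpha_ie_0^*$, with $\eta_i\in\R^{p,q}$. Then $y_in(v)\in\widehat O$ if and only if
\[
q_i(v):=\alpha_i+\langle v,\eta_i\rangle-\tfrac12\beta_iQ(v)>0.
\]
In particular $\alpha_i>0$. After extraction, the $\beta_i$ are all non-negative or all non-positive, and $(\alpha_i,\eta_i,\beta_i)$ tends to a limit $(\alpha,\eta,\beta)\neq0$.

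Choose a small vector $v$ such that $Q(v)\neq0$, $\beta_iQ(v)\leq0$ for all $i$, and $\langle v,\eta\rangle\neq0$ if $\eta\neq0$. This is possible because $Q$ is indefinite. After changing the sign of $v$ and extracting again, we have $\langle v,\eta_i\rangle\geq0$. Then $q_i(\tau v)>0$ for $\tau\in[0,1]$, and $q_i(v)$ has a positive limit.

It follows that $J(y_in(v))=\exp(J(y_i),v)$. These frames are bounded, and we may assume that they converge. It also follows that there is a compact ball $\mathcal B$ around $1$ in $G$ with $y_in(v)\mathcal B\subset\widehat O$ for all large $i$.

Since $J$ is a local isometry, $J(y_in(v)\mathcal B)$ contains a ball of fixed radius around $J(y_in(v))$. For a fixed large $i$, it therefore contains $J(y_jn(v))$ for all $j\geq i$. By injectivity, $y_jn(v)\in y_in(v)\mathcal B$. So $(y_j)$ is bounded.
\end{proof}

Let $J=J_b$. On $K\cap\widehat O$, the map $J$ is Lipschitz for the path metric and has bounded image. The part of a side that lies within distance $\varepsilon$ of its boundary point has intrinsic diameter $O(\varepsilon)$. So $J$ extends continuously and equivariantly to the frames over $\partial O$, along each side. We denote this extension by $\overline J$. At a vertex it may depend on the side.

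If $\gamma$ is a curve in $G$ lying over $\partial_sO$, then $\overline J\circ\gamma$ follows $\gamma$. This is seen by approximating $\gamma$ in the $C^1$ topology by curves in $\widehat O$.

\subsection{Inverting the sequence}

Let $v\in\g_{-1}$ satisfy $Q(v)\neq0$. Put $w=w_+$ if $Q(v)<0$, and $w=w_-$ if $Q(v)>0$. The point $n(v)o$ lies in the open orbit $wO=\exp(\g_1)wo$. So we can write
\begin{equation}\label{eq:bruhat}
n(v)=\exp(\xi_v)\,w\,h_v,\qquad \xi_v\in\g_1,\quad h_v\in P.
\end{equation}

\begin{lemma}\label{lem:invert}
Let $(f_k)$ be homothetic, with source $b$ and target $b'$. For every small $v$ with $Q(v)\neq0$, a subsequence of $(f_k^{-1})$ is homothetic, with source $\exp(b',v)h_v^{-1}$ and target $\overline J_b(w)$, the latter being computed along some side of $O$ at $wo$. Every side at every vertex occurs for a suitable choice of $v$ and of the subsequence.
\end{lemma}

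\begin{proof}
Put $v_k=e^{t_k}R_k^{-1}v$. The curve $\tau\mapsto n(\tau v_k)o$, $0\leq\tau\leq1$, lies in $O$. It meets a generic hyperplane of $V$ in at most two points, so its length is bounded independently of $k$, by Crofton's formula. Lift it to a curve $\gamma_k$ in $K\cap\widehat O$ that starts at $1$ and has bounded length.

By Lemma \ref{lem:bounded}, the curves $J_b\circ\gamma_k$ stay in a compact set. So, for large $k$, $\gamma_k$ is followed from $b_k$ by a curve $\beta_k$, and the distance from $\beta_k(1)$ to $J_b(\gamma_k(1))$ tends to $0$.

We have $d_k^{-1}n(\tau v)=n(\tau v_k)d_k^{-1}$. So Lemma \ref{lem:slide}, applied to $f_k^{-1}(b_k')=b_kd_k^{-1}$, gives
\[
f_k^{-1}(\exp(b_k',v))=\beta_k(1)\cdot\gamma_k(1)^{-1}d_k^{-1}n(v).
\]
Now $w^{-1}d_k^{-1}w=d(t_k,R_k^{-1})$. Hence \eqref{eq:bruhat} gives
\[
d_k^{-1}n(v)=\varepsilon_k\,w\,d(t_k,R_k^{-1})\,h_v,\qquad \varepsilon_k=\exp(e^{-t_k}R_k^{-1}\xi_v)\to1.
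\]
The element $m_k=\gamma_k(1)^{-1}\varepsilon_kw$ lies in $P$ and is bounded, and
\[
f_k^{-1}\big(\exp(b_k',v)h_v^{-1}\big)=\beta_k(1)m_k\cdot d(t_k,R_k^{-1}).
\]
The distance from $\beta_k(1)m_k$ to $J_b(\varepsilon_kw)$ tends to $0$. After extraction, the points $\varepsilon_kwo=n(v_k)o$ lie in a single side, and $J_b(\varepsilon_kw)\to\overline J_b(w)$. This proves the first assertion.

In the coordinates around $wo$, the point $n(v_k)o$ is $2v_k/|Q(v_k)|$. So the side is the component of $\{Q\neq0\}$ that contains $v_k$. The sign of $Q(v)$ selects the vertex. If there are two sides, they are exchanged by $v\mapsto-v$. This proves the second assertion.
\end{proof}

\begin{lemma}\label{lem:target}
Let $b'$ be the target of a homothetic sequence. There is a chart $J'$ over a coordinate ball $\{n(v)o:|v|<\varepsilon\}$ with $J'(1)=b'$. Its restriction to each component of $\{Q\neq0\}$ in this ball extends to a patch over $w_+O$ or $w_-O$.
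\end{lemma}

\begin{proof}
By Lemmas \ref{lem:invert} and \ref{lem:patch}, $\kappa$ vanishes at $\exp(b',v)$ for all small non-null $v$. By continuity, it vanishes there for all small $v$. So $\pi(b')$ has a conformally flat neighbourhood, and $J'$ exists.

For a small non-null $v$, the frame $J'(\exp(\xi_v)w)=\exp(b',v)h_v^{-1}$ is a source. It defines a patch over $\exp(\xi_v)wO=wO$. This patch agrees with $J'$ at one frame over $n(v)o$, hence over the whole component containing $v$.
\end{proof}

\subsection{Crossing the boundary of a patch}

\begin{lemma}\label{lem:cross}
Let $J$ be a patch over $O$ or $-O$. Let $x\in\partial O$, and let $\Sigma$ be a side at $x$ of the domain of $J$. Near $x$, the restriction of $J$ to $\Sigma$ extends to a chart over a neighbourhood $W$ of $x$. The restriction of this chart to each component of $W\setminus\partial O$ extends to a patch over $O$ or $-O$.
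\end{lemma}

\begin{proof}
An element of $G$ that sends $O$ to $\pm O$ preserves the pair $\{O,-O\}$. After a left translation, we may therefore assume that $J=J_b$.

\emph{Case 1: $x=wo$ is a vertex.} By Lemma \ref{lem:invert}, the frame $\overline J(w)$, computed along $\Sigma$, is a target. Let $J'$ be the chart given by Lemma \ref{lem:target}. Then $y\mapsto J'(w^{-1}y)$ is a chart near $x$, with value $\overline J(w)$ at $w$.

For $u$ in the cone $\Sigma$, this chart and $\overline J$ both follow the curve $\tau\mapsto wn(\tau u)$ from the same initial frame. So they agree over $\Sigma$. The patches of Lemma \ref{lem:target} become patches over $ww_\pm O$, and each of these sets is $O$ or $-O$.

\emph{Case 2: $x\in\partial_sO$.} The rays of $x+\tau e_0^*$, $\tau\geq0$, form a path in $\partial_sO$ that tends to a vertex. Take a point $x_1$ on this path, close to the vertex. The side of $O$ at $x_1$ is contained in a side at the vertex.

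By Case 1, there is a patch $J_1$ over $-O$ such that $J$ and $J_1$ are restrictions of one chart near $x_1$. So $\overline J$ and $\overline J_1$ agree over $x_1$. Both maps follow the curves lying over $\partial_sO$. Hence they agree over the connected component of $\partial_sO$ containing $x_1$, which contains $x$.

Near $x$, the maps $J$ and $J_1$ therefore glue to a continuous equivariant map. Outside a smooth hypersurface, its differential is $\omega^{-1}\circ\omega_G$, and this expression is continuous everywhere. So the glued map is $C^1$ with that differential. It is then smooth, and it is a chart.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Let $b$ be a source. Let $M_0$ be the connected component containing $\pi(b)$ of the open set where $M$ is locally conformally flat. The chart $J_b$ determines a developing map $\mathcal D:\widetilde M_0\to\X$ and a point $\tilde x\in\widetilde M_0$ with $\mathcal D(\tilde x)=o$. Give $\X=\mathbf S^p\times\mathbf S^q$ the product of the round Riemannian metrics, and pull this metric back by $\mathcal D$.

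Let $c:[0,\infty)\to\X$ be a geodesic starting at $o$, viewed as a curve of unit vectors in $V$. The function $\tau\mapsto\langle c(\tau),e_0^*\rangle$ is analytic and non-zero at $0$. So $c$ meets $\partial O$ at a discrete set of times.

We continue the chart $J_b$ along $c$. Between two consecutive such times, the continuation is a patch over $O$ or $-O$. At each such time, Lemma \ref{lem:cross} continues it across $\partial O$ into a new patch. Hence $c$ lifts to $\widetilde M_0$ for all time.

All geodesics issuing from $\tilde x$ are thus defined for all time. By the Hopf--Rinow theorem, $\widetilde M_0$ is complete. So the local isometry $\mathcal D$ is a covering map, and $\widetilde M_0$ is conformally diffeomorphic to $\widetilde{\Ein}{}^{p,q}$.

In particular, every curve in $G$ can be followed from any frame over $M_0$, without leaving $\pi^{-1}(M_0)$. Every curve in $B$ follows some curve in $G$. By uniqueness of solutions, a curve in $B$ that starts over $M_0$ stays over $M_0$. Since $M$ is connected, $M_0=M$.
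\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Applications to discrete groups}\label{s:corollaries}

A product of regular maps is regular. So is the composition of a regular map with a proper homomorphism. An action that is faithful at large scale is a proper homomorphism to $\Conf(M,g)$.

\begin{proof}[Proof of Corollary \ref{cor:products}]
Each $\Gamma_i$ receives a regular map from the rooted binary tree. This is clear if $\Gamma_i$ contains a free sub-semigroup, and it follows from \cite{BS} if $\Gamma_i$ is non-amenable. The tree $T$ maps regularly to the rooted binary tree. The Cayley graph of $\Lambda$ contains a bi-infinite geodesic. So $T^p\times\Z$ maps regularly to $\Conf(M,g)$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lattices}]
The group $\Gamma$ is quasi-isometric to a product of symmetric spaces of non-compact type and thick Euclidean buildings, of total rank $r$. By \cite[Theorem 1.1]{BN}, applied to each factor, $T^r$ embeds quasi-isometrically in $\Gamma$. Since $T$ contains a line, Theorem \ref{thm:main} gives $r\leq p+1$ and assertion (1).

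For (2), let $\alpha:\Gamma\to\Conf(M,g)$ be the action. Let $H$ be a compactly generated closed subgroup of the centralizer of $\alpha(\Gamma)$. We claim that the homomorphism $\Gamma\times H\to\Conf(M,g)$ is proper.

Suppose that $\alpha(\gamma_k)h_k$ is bounded. For each element $s$ of a finite generating set of $\Gamma$, the element $\alpha(\gamma_ks\gamma_k^{-1})$ is the conjugate of $\alpha(s)$ by $\alpha(\gamma_k)h_k$. It is therefore bounded, and $\gamma_ks\gamma_k^{-1}$ takes finitely many values. The centre of $\Gamma$ is finite by Borel's density theorem. So $\gamma_k$ takes finitely many values, and $h_k$ is bounded. This proves the claim.

If $H$ is not compact, it is quasi-isometric to an infinite connected graph of bounded degree. Such a graph contains a ray, so $H$ receives a regular map from $\Z$. Then $T^p\times\Z$ maps regularly to $\Conf(M,g)$, and $M$ is standard by Theorem \ref{thm:main}.
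\end{proof}

\begin{thebibliography}{BFM09}

\bibitem[BFM09]{BFM} U. Bader, C. Frances and K. Melnick, \emph{An embedding theorem for automorphism groups of Cartan geometries}, Geom. Funct. Anal. 19 (2009).

\bibitem[BaN02]{BaN} U. Bader and A. Nevo, \emph{Conformal actions of simple Lie groups on compact pseudo-Riemannian manifolds}, J. Differential Geom. 60 (2002).

\bibitem[BS97]{BS} I. Benjamini and O. Schramm, \emph{Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant}, Geom. Funct. Anal. 7 (1997).

\bibitem[BST12]{BST} I. Benjamini, O. Schramm and \'A. Tim\'ar, \emph{On the separation profile of infinite graphs}, Groups Geom. Dyn. 6 (2012).

\bibitem[Be22]{Be} O. Bensaid, \emph{Coarse embeddings of symmetric spaces and Euclidean buildings}, arXiv:2201.06442.

\bibitem[BN24]{BN} O. Bensaid and T. Nguyen, \emph{Embedding products of trees into higher rank}, arXiv:2405.02226.

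\bibitem[BFH22]{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

\bibitem[BRH16]{BRH} A. Brown and F. Rodriguez Hertz, \emph{Smooth ergodic theory of $\Z^d$-actions, part 1: Lyapunov exponents, dynamical charts, and coarse Lyapunov manifolds}, preprint (2016).

\bibitem[DG91]{DG} G. D'Ambra and M. Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry 1 (1991).

\bibitem[Fe71]{Fe} J. Lelong-Ferrand, \emph{Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes}, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971).

\bibitem[Fr05]{Fr1} C. Frances, \emph{Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel}, Math. Ann. 332 (2005).

\bibitem[Fr12]{Fr2} C. Frances, \emph{D\'eg\'en\'erescence locale des transformations conformes pseudo-riemanniennes}, Ann. Inst. Fourier 62 (2012).

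\bibitem[Fr15]{Fr3} C. Frances, \emph{About pseudo-Riemannian Lichnerowicz conjecture}, Transform. Groups 20 (2015).

\bibitem[Fr21]{Fr4} C. Frances, \emph{Isometry group of Lorentz manifolds: a coarse perspective}, arXiv:2102.09213.

\bibitem[FM13]{FM} C. Frances and K. Melnick, \emph{Formes normales pour les champs conformes pseudo-riemanniens}, Bull. Soc. Math. France 141 (2013).

\bibitem[FZ05]{FZ} C. Frances and A. Zeghib, \emph{Some remarks on conformal pseudo-Riemannian actions of simple Lie groups}, Math. Res. Lett. 12 (2005).

\bibitem[Gr88]{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle, Travaux en Cours 33, Hermann, 1988.

\bibitem[Ko72]{Ko} S. Kobayashi, \emph{Transformation groups in differential geometry}, Springer, 1972.

\bibitem[Ob71]{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971).

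\bibitem[Pe20]{Pe1} V. Pecastaing, \emph{Conformal actions of higher rank lattices on compact pseudo-Riemannian manifolds}, Geom. Funct. Anal. 30 (2020).

\bibitem[Pe19]{Pe2} V. Pecastaing, \emph{Projective and conformal closed manifolds with a higher-rank lattice action}, arXiv:1910.06199.

\bibitem[Sh97]{Sh} R. W. Sharpe, \emph{Differential geometry: Cartan's generalization of Klein's Erlangen program}, Springer, 1997.

\bibitem[Zi87]{Zi} R. J. Zimmer, \emph{Split rank and semisimple automorphism groups of $G$-structures}, J. Differential Geom. 26 (1987).

\end{thebibliography}

\end{document}
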